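\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\DC}{\mathsf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Small values of real quadratic forms in five variables}
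\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every non-singular indefinite real quadratic form $Q$ in at least five variables, we show that the inequality $|Q(\x)|<1/H$ has a non-trivial integer solution of size $O(H^{2+\ve})$. Birch and Davenport proved this for diagonal forms in 1958, but for general quinary forms the best exponent known was $12$. For positive definite irrational quinary forms with algebraic coefficients, the same method counts the lattice points in the ellipsoid $Q\leq X$ with an error $O(X^{5/4+\ve})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q\in\R[X_1,\ldots,X_n]$ be a non-singular quadratic form in $n\geq5$ variables. We use the same letter for its symmetric matrix, and call $Q$ irrational if it is not a real multiple of a form with integer coefficients. Our subject is the size of the integer vectors needed to bring $Q$ close to a given value. That value will be zero when $Q$ is indefinite, and a large real number when $Q$ is positive definite.

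\subsection{Indefinite forms}

For $H\geq1$, let $\Lambda(Q;H)$ be the least norm of a non-zero $\x\in\Z^n$ with
$$
|Q(\x)|<1/H.
$$
Integral forms suggest what to aim for. By the theorems of Meyer and Cassels \cite{cassels}, an indefinite integral form $F$ in five variables has a non-trivial zero of norm $O(\|F\|^2)$. Browning and Dietmann \cite{brd} discuss this bound and its counterparts in more variables. For $Q=F/\|F\|$ and $H=\|F\|$ it reads $\Lambda(Q;H)\ll H^2$, and one would like to know whether this survives for arbitrary real coefficients.

Birch and Davenport \cite{bd} showed that it essentially does when $Q$ is diagonal, obtaining $\Lambda(Q;H)\ll H^{2+\ve}$. Their argument rests on the factorisation of the relevant exponential sum. For general forms, even the finiteness of $\Lambda(Q;H)$ is Oppenheim's conjecture, which was proved by Margulis \cite{margulis}. Effective versions are now available from three variables onwards, with a logarithmic rate by Lindenstrauss and Margulis \cite{lm}, and with a polynomial rate of unspecified exponent by Lindenstrauss, Mohammadi, Wang and Yang \cite{lmwy}. The best explicit result for $n=5$ is that of Buterus, G\"otze, Hille and Margulis \cite{bghm}, namely
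$$
\Lambda(Q;H)\ll H^{12+\ve}.
$$
Our main result removes the difference between diagonal and general forms.

\begin{theorem}\label{t1}
Let $n\geq5$ and let $Q\in\R[X_1,\ldots,X_n]$ be a non-singular indefinite quadratic form. Then
$$
\Lambda(Q;H)\ll H^{2+\ve}
$$
for any $H\geq1$ and $\ve>0$. The implied constant is effective, and depends only on $n$, $\ve$ and upper bounds for $\|Q\|$ and $\|Q^{-1}\|$.
\end{theorem}

No Diophantine condition is imposed on $Q$. For $n=5$ the exponent $2$ is the square-root barrier in the circle method: a box of side $P$ should contain about $P^3/H$ solutions, and this exceeds $P^{5/2}$ precisely when $P>H^2$. The forms $\vartheta X_1^2-X_2^2-\cdots-X_n^2$ show that Theorem \ref{t1} contains Heilbronn's theorem \cite{heil} on the fractional parts of $\vartheta x^2$. We do not claim that the exponent is best possible. It cannot be lowered below $1$ for any $n$, as one sees by taking $H=p$ prime and $\vartheta=1+1/p$. Exponents below $2$ are known when $Q$ has many eigenvalues of each sign; see Baker and Schlickewei \cite{bs}, the paper \cite{bghm}, and for diagonal forms Buterus, G\"otze and Hille \cite{bgh}.

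\subsection{Positive definite forms}

When $Q$ is positive definite, put
$$
E_Q(X):=\#\{\x\in\Z^n:Q(\x)\leq X\}-\vol\{\x\in\R^n:Q(\x)\leq X\}.
$$
For irrational $Q$ we have $E_Q(X)=o(X^{n/2-1})$, by Bentkus and G\"otze \cite{bg} for $n\geq9$ and by G\"otze \cite{g} for $n\geq5$. It follows that the gaps between the values of $Q$ tend to zero, as Davenport and Lewis had conjectured. A power saving under a Diophantine condition is given in \cite{bghm}. Much earlier, Jarn\'{\i}k \cite{j} had obtained $E_Q(X)\ll X^{n/4+\ve}$ for almost all diagonal forms. In five variables we reach his exponent for every irrational algebraic form.

\begin{theorem}\label{t2}
Let $Q$ be an irrational positive definite quadratic form in five variables, with algebraic coefficients. Then
$$
E_Q(X)\ll_{Q,\ve}X^{5/4+\ve}
$$
for any $X\geq1$ and $\ve>0$.
\end{theorem}

Here the constant is ineffective, because we use Roth's theorem \cite{roth}. An irrational form remains irrational when all but five suitably chosen variables are set equal to zero. This gives the following consequence.

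\begin{cor}
Let $Q$ be an irrational positive definite quadratic form in $n\geq5$ variables, with algebraic coefficients. Then for every real $X\geq1$ there exists $\x\in\Z^n$ with $|Q(\x)-X|\ll_{Q,\ve}X^{-1/4+\ve}$.
\end{cor}

\subsection{Outline of the paper}

In \S\ref{prelim} we deduce both theorems from a mean value estimate, which gives square-root cancellation on average in the theta sum of $Q$ unless $Q$ is very close to a rational form. In \S\ref{mean} we reduce this estimate to counting rational symmetric matrices near the line $\R Q$. That step uses the integral inequalities of Eskin, Margulis and Mozes \cite{emm}, which were applied to theta sums in \cite{bghm}, with varying exponents as in Benoist and Quint \cite{bq}.

The new ingredient is the count itself, which occupies \S\S\ref{chains} and \ref{count}. We regard the matrices as rational Lagrangian subspaces. Wherever they are too dense, they turn out to lie on a rational family that we call a chain, either wholly or in four of their five dimensions. A chain of rank $5$ can be prolonged, producing an even greater excess at a coarser scale. A chain of rank $4$ repels other matrices, so that the excess is cancelled by a deficit nearby. In spirit this resembles the linearisation of Dani and Margulis \cite{dm}, and Huxley's treatment \cite{hux} of rational points near a curve. Lemma \ref{couple} adapts a divisor argument from \cite{bd}.

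\begin{notation}
We write $|\x|$ for the Euclidean norm, $\|A\|$ for the operator norm and $|I|$ for the length of an interval. The zero lattice has determinant $1$. We fix $\delta\in(0,1/100)$, take $P$ to be large, and put
$$
T:=P^{\delta}.
$$
The symbol $o(\cdot)$ refers to $P\to\infty$. The number $\ve>0$ is small in terms of $\delta$ and may change from line to line. Implied constants may depend on $\delta$, $\ve$, $\|Q\|$ and $\|Q^{-1}\|$, while the exponent in $P^{O(1)}$ is absolute.
\end{notation}

\section{Preliminaries}\label{prelim}

In Theorem \ref{t1}, the five-dimensional subspaces on which $Q$ is non-singular and indefinite form a non-empty open set, so one of them is rational. By compactness, finitely many such subspaces serve for all $Q$ with $\|Q\|$ and $\|Q^{-1}\|$ bounded. We therefore take $n=5$ from now on, allowing $Q$ to have any signature.

Equip $\R^{10}$ with the symplectic form $\omega((\x,\z),(\x',\z'))=\x.\z'-\z.\x'$. For $t\in\R$ and $y>0$, define a norm by
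$$
|(\x,\z)|_{t,y}^2:=y|\x|^2+y^{-1}|\z-tQ\x|^2.
$$
Let $\det_{t,y}\Gamma$ be the determinant of a sublattice $\Gamma\subseteq\Z^{10}$ in this norm, and put
$$
\alpha(t,y):=\max_{\Gamma}\,({\det}_{t,y}\Gamma)^{-1},\qquad
\beta(t,y):=\max_{\mathbf{0}\neq\bw\in\Z^{10}}|\bw|_{t,y}^{-2}.
$$
The norm is obtained from the standard one by a symplectic map. Hence a primitive $\Gamma$ has the same determinant as its symplectic complement $\Gamma^\perp$, and Minkowski's theorem gives
\begin{equation}\label{mink}
{\det}_{t,y}\Gamma\gg\beta(t,y)^{-\min\{j,10-j\}/2}
\end{equation}
for every $\Gamma$ of rank $j$. In particular $\alpha\ll\beta^{5/2}$. Note also that $y\beta(t,y)$ is non-decreasing in $y$, and that $1\ll\beta(t,y)\leq1/y$ for $y\leq1$.

For a rational symmetric $5\times5$ matrix $A$, set
$$
L_A:=\{\x\in\Z^5:A\x\in\Z^5\},\quad d(A):=[\Z^5:L_A],\quad W_A:=\{(\x,A\x):\x\in\Q^5\}.
$$
Up to sign, the Pl\"ucker coordinates of $W_A\cap\Z^{10}$ are $d(A)$ times the minors of $A$ of orders $0,\ldots,5$. Thus $d(A)$ is the least common denominator of these minors. We say that $Q$ satisfies the condition $\DC(H)$ if
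\begin{equation}\label{DC}
\|B\|^4d(B)^2\big(P^{-2}+H\|Q-\lambda B\|\big)\geq T^{-1}
\end{equation}
for all rational symmetric $B$ and real $\lambda$ with $\|Q-\lambda B\|\leq\frac12\|Q^{-1}\|^{-1}$. This condition becomes weaker as $H$ grows. Our mean value estimate is as follows.

\begin{pro}\label{p1}
Let $1\leq H\leq P$ and $P^{-2}\leq y\leq1$. If $Q$ satisfies $\DC(H)$, then
$$
\int_{1/T}^H\alpha(t,y)^{1/2}\dd t\ll T^5H.
$$
\end{pro}

Along the way we shall prove, with no condition on $Q$, that
\begin{equation}\label{beta}
\int_I\beta(t,y)\dd t\ll y^{-\ve}(1+|I|)
\end{equation}
for every interval $I$ and $0<y\leq1$.

A \emph{point of type $(D,\eta)$} is a pair $(t,A)$, with $t$ real and $A$ rational symmetric, such that
$$
d(A)\leq D,\qquad\|A-tQ\|\leq\eta.
$$
We say that it lies in an interval if $t$ does. A set of such points is \emph{separated} if their values of $t$ differ by at least $4\|Q^{-1}\|\eta$. Let $N(D,\eta,H)$ be the largest cardinality of a separated set in $[-H,H]$.

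\begin{pro}\label{p2}
Let $1\leq H\leq2P$, $D\geq1$ and $\eta\geq P^{-2}$. If $Q$ satisfies $\DC(H)$, then
$$
N(D,\eta,H)\ll T^4\big(1+HD^{1/2}\eta^{1/4}\big).
$$
\end{pro}

In the rest of this section we deduce the theorems from Proposition \ref{p1} and \eqref{beta}. Let $Q_+$ be the positive definite square root of the matrix $Q^2$, and put
$$
\theta(t):=\sum_{\x\in\Z^5}\exp\big(\pi itQ(\x)-\pi P^{-2}Q_+(\x)\big).
$$
Expand $|\theta(t)|^2$, fix the difference of the two variables, and apply Poisson summation to the remaining sum. This bounds $|\theta(t)|^2$ by $O(P^5)$ times a Gaussian sum over $\Z^{10}$ in the norm $|\cdot|_{t,P^{-2}}$. By Minkowski's second theorem we obtain the familiar estimate
\begin{equation}\label{weyl}
\theta(t)\ll P^{5/2}\alpha(t,P^{-2})^{1/2}.
\end{equation}
Let $\theta_0(t)=\det(P^{-2}Q_+-itQ)^{-1/2}$ be the corresponding integral over $\R^5$, and write $\tau=(t^2+P^{-4})^{1/2}$. Then $\theta_0(t)\ll\tau^{-5/2}$, and Poisson summation gives
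\begin{equation}\label{poisson}
|\theta(t)-\theta_0(t)|\leq|\theta_0(t)|\sum_{\z\neq\mathbf{0}}\exp\big(-\pi(P\tau)^{-2}Q_+^{-1}(\z)\big)\ll P^5\tau^{5/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Put $H=P^{1/2}T^{-6}$. Since $\delta$ is arbitrary, it suffices to find $\x\in\Z^5$ with $0<|\x|\leq PT$ and $|Q(\x)|\leq T/H$. Suppose that there is none.

We use Cassels' theorem in the form given by Birch and Davenport \cite{bd2}: if a quadratic form $B$ is integral on a lattice $L$ of rank $5$ in $\R^5$, and has a non-trivial zero in $L$, then it has one with $|\x|\ll\|B\|^2\det L$. Any $B$ occurring in \eqref{DC} is indefinite and is integral on $L_B$. By Meyer's theorem it therefore has a non-trivial integer zero with $|\x|^2\ll\|B\|^4d(B)^2$. If \eqref{DC} failed, this zero would satisfy $|\x|^2\ll P^2/T$ and $|Q(\x)|\ll1/(TH)$. Hence $\DC(H)$ holds.

Let $w$ be a fixed smooth function, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Integrating term by term, we find that
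$$
\int_{\R}\theta(t)w(t/H)\dd t\ll H,
$$
since the terms with $\x\neq\mathbf{0}$ are negligible by our assumption. On the other hand, \eqref{poisson} shows that the range $|t|\leq1/P$ contributes $\sigma P^3+O(P^{3/2})$. Here, if $Q$ has signature $(r,s)$,
$$
\sigma=|\det Q|^{-1/2}\int_\R\frac{\mathrm{d}u}{(1-iu)^{r/2}(1+iu)^{s/2}}
=\frac{\pi\Gamma(3/2)}{|2\det Q|^{1/2}\Gamma(r/2)\Gamma(s/2)}\gg1.
$$
For $1/P\leq|t|\leq1/T$ we have $|\theta(t)|^{1/5}\ll PT^{-1/2}$ by \eqref{poisson}, and $|\theta(t)|^{4/5}\ll P^2\beta(t,P^{-2})$ by \eqref{weyl}. By \eqref{beta}, this range contributes $O(P^{3+\ve}T^{-1/2})$. Finally, \eqref{weyl} and Proposition \ref{p1} show that the range $1/T\leq|t|\leq H$ contributes $O(P^3/T)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Here the constants may depend on $Q$ itself. Both $Q$ and $Q^{-1}$ have two entries whose ratio is an algebraic irrational. Take $B,\lambda$ as in \eqref{DC}, and put $R=d(B)\|B\|^2$. If $\|B\|\geq1$, then $d(B)B$ is an integer matrix of norm at most $R$. If $\|B\|\leq1$, the same holds for $d(B)(\det B)B^{-1}$. Roth's theorem, applied to $Q$ or to $Q^{-1}$, gives $\|Q-\lambda B\|\gg R^{-2-\ve}$. Thus $Q$ satisfies $\DC(1)$, and by symmetry so does $Q^{-1}$.

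We claim that
\begin{equation}\label{dyad}
\int_u^{2u}\alpha(t,P^{-2})^{1/2}\frac{\mathrm{d}t}{t}\ll T^5\qquad(1/P\leq u\leq P/2).
\end{equation}
For $u\geq1/2$ this follows from Proposition \ref{p1}. For $y\leq t$, interchanging $\x$ and $\z$ turns $|\cdot|_{t,y}$ into a norm comparable with the norm $|\cdot|_{1/t,\,y/t^2}$ formed from $Q^{-1}$. For $u<1/2$ the claim therefore follows from Proposition \ref{p1} for $Q^{-1}$, with $H=1/u$ and $y=(Pu)^{-2}$.

Take $P=X^{1/2}$, and note that $Q_+=Q$. Let $\psi_\pm$ be the convolution of the characteristic function of $[-1,X\pm P^{-1/2}]$ with a smooth probability density, scaled to be supported in $[-P^{-1/2},P^{-1/2}]$. The number of lattice points lies between the two sums $\sum_\x\psi_\pm(Q(\x))$, and the corresponding integrals differ from the volume by $O(P^{5/2})$. The Fourier transform of $\psi_\pm(v)e^{\pi v/X}$ is $O(\min\{P^2,|t|^{-1}\})$, and decays rapidly for $|t|>P^{1/2}$. Hence
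$$
E_Q(X)\ll P^{5/2}+\int_{-P}^P|\theta(t)-\theta_0(t)|\min\{P^2,|t|^{-1}\}\dd t.
$$
We use \eqref{poisson} for $|t|\leq1/P$. Elsewhere we use \eqref{weyl}, \eqref{dyad} and $\theta_0(t)\ll|t|^{-5/2}$. This gives $E_Q(X)\ll P^{5/2}T^5\log P$, as required.
\end{proof}

\section{Reduction to a counting problem}\label{mean}

In this section we prove \eqref{beta}, and deduce Proposition \ref{p1} from Proposition \ref{p2}. We pass from the scale $y$ to the scale $y/S$, where $S$ is a large constant.

\begin{lemma}\label{single}
Let $\Gamma\subset\Z^{10}$ be primitive, of rank $1\leq j\leq9$. Then
\begin{equation}\label{contract}
\int_{-1}^1({\det}_{t+uy,\,y/S}\Gamma)^{-s}\dd u\ll({\det}_{t,y}\Gamma)^{-s}
\end{equation}
for $s=2/\min\{j,10-j\}$. If $\Gamma=\Gamma^\perp$, then \eqref{contract} also holds for $s=1/2$, unless $\Gamma=W_A\cap\Z^{10}$ with $\|A-tQ\|\ll y$. The implied constants are independent of $S$.
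\end{lemma}

\begin{proof}
In the coordinates $(\xi,\zeta)=(y^{1/2}\x,\,y^{-1/2}Q^{-1}(\z-tQ\x))$, the change of parameters acts by $(\xi,\zeta)\mapsto(S^{-1/2}\xi,S^{1/2}(\zeta-u\xi))$. This is the action of an element $g_u\in\mathrm{SL}_2(\R)$ on $\R^5\otimes\R^2$. The $j$th exterior power is a sum of irreducible representations, with highest weights $m\leq\min\{j,10-j\}$. Each may be realised on the polynomials of degree at most $m$, with $g_up(Z)=S^{m/2}p(u+Z/S)$.

The Pl\"ucker vector of $\Gamma$ has a component $p$ with $\|p\|\gg\det_{t,y}\Gamma$, and we may assume that $m\geq1$. Write $p$ as a multiple of $\prod_{i\leq m}(\zeta_i-Z\xi_i)$, with complex $\xi_i,\zeta_i$ such that $\max\{|\xi_i|,|\zeta_i|\}=1$. Then
$$
\|g_up\|\asymp\|p\|S^{m/2}\prod_{i\leq m}h_i(u),\qquad h_i(u):=|\zeta_i-u\xi_i|+|\xi_i|/S.
$$
Since $\int_{-1}^1h_i(u)^{-2}\dd u\ll S$, H\"older's inequality gives \eqref{contract} for $s\leq2/m$.

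There remains the case $m=5$, $s=1/2$. If some $|\xi_i|\leq1/2$, then $h_i\geq1/2$, and we apply H\"older's inequality to the other four factors. Otherwise the leading coefficient of $p$ has modulus $\gg\det_{t,y}\Gamma$. The unique component with $m=5$ is $p(Z)=\det(\zeta-Z\xi)$, where $\xi,\zeta$ are now the matrices formed from a basis of $\Gamma$. So $\|\zeta\xi^{-1}\|\ll1$ by Cramer's rule. Thus $\Gamma$ spans the graph of a rational matrix $A$ with $\|A-tQ\|\ll y$, and $A$ is symmetric because $\Gamma=\Gamma^\perp$.
\end{proof}

Let $a(j)$ be one of the two concave functions
$$
a_1(j)=\tfrac12\min\{j,10-j\},\qquad a_2(j)=\tfrac12\min\{j,10-j,4\}.
$$
Put $\kappa=S^{-50}$. For primitive $\Gamma$ of rank $1\leq j\leq9$, define
$$
f_\Gamma(t,y):=\big(\kappa^{j(10-j)}/{\det}_{t,y}\Gamma\big)^{1/a(j)},\qquad f:=\max\{1,\max_\Gamma f_\Gamma\}.
$$
In passing from $(t,y)$ to $(t+uy,y/S)$ with $|u|\leq1$, each $f_\Gamma$ grows by a factor of at most $S^{18}$. Call $\Gamma$ dominant if $f_\Gamma(t,y)\geq S^{-18}f(t,y)$.

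Suppose that $\Gamma\neq\Gamma'$ are dominant and of the same rank $j$. Their intersection and sum have ranks $j\mp i$, with $i\geq1$. The standard inequality $\det(\Gamma\cap\Gamma')\det(\Gamma+\Gamma')\leq\det\Gamma\det\Gamma'$ gives
$$
\kappa^{-2i^2}f^{2a(j)-a(j-i)-a(j+i)}\leq S^{90},
$$
which is impossible. So there is at most one dominant lattice of each rank, and one of rank $5$ must satisfy $\Gamma=\Gamma^\perp$. Applying Lemma \ref{single} to the dominant lattices, we obtain
\begin{equation}\label{step}
\frac12\int_{-1}^1f(t+uy,y/S)\dd u\leq Cf(t,y)+O_S(g(t,y)),
\end{equation}
with $C\geq1$ independent of $S$. Here $g=0$ if $a=a_1$, while for $a=a_2$ we take
$$
g(t,y):=\max\big\{y^{-5/4}d(A)^{-1/2}:\|A-tQ\|\leq Cy\big\}.
$$
Hence $\int_If(t,y/S)\dd t$ is at most the integral of the right hand side of \eqref{step} over $I+[-y,y]$. We now fix $S$ with $C\leq S^\ve$, and iterate. For $a=a_1$ we have $\beta\ll f$, and $f\ll1$ when $y\asymp1$. This proves \eqref{beta}.

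\begin{proof}[Proof of Proposition \ref{p1}]
Take $a=a_2$, so that $\alpha^{1/2}\ll f\ll y^{-5/4}$. Let $y_0$ be a sufficiently small constant multiple of $1/T$. We may assume that $y\leq y_0$. Stopping the iteration just before the scale exceeds $y_0$, we get
$$
\int_{1/T}^Hf(t,y)\dd t\ll P^\ve\Big(T^{5/4}H+\sup_{y\leq y'\leq y_0}\int_{1/(2T)}^{2H}g(t,y')\dd t\Big).
$$
Put $\eta=Cy'$. Matrices with $d(A)\geq\eta^{-5/2}$ contribute $O(H)$ to the last integral. Those with $D/2<d(A)\leq D$ contribute $O(D^{-1/2}\eta^{-1/4}N(D,\eta,2H))$. If any such matrix occurs, then \eqref{DC} with $B=A$ and $\lambda=1/t$ gives $H^4D^2\eta\gg1/T$. By Proposition \ref{p2} the contribution is then $O(T^{17/4}H)$. It remains to sum over $O(\log P)$ dyadic values of $D$.
\end{proof}

\section{Chains}\label{chains}

Throughout this section we assume that
\begin{equation}\label{range}
1\leq H\leq P^2,\qquad D\geq1,\qquad P^{-2}\leq\eta\leq D^{-2/5}.
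\end{equation}
Unless stated otherwise, points belong to a fixed separated set of type $(D,\eta)$ in $[-H,H]$. Most of our Diophantine inequalities come from the following observation.

\begin{lemma}\label{pair}
Let $\Gamma,\Gamma'$ be Euclidean lattices. Suppose that a bilinear map $\Gamma\times\Gamma'\to\Z$ has rank $r$, norm at most $\mu$, and kernels $Z\subseteq\Gamma$ and $Z'\subseteq\Gamma'$. Then
$$
\det Z\det Z'\leq\mu^r\det\Gamma\det\Gamma'.
$$
\end{lemma}

\begin{proof}
The induced pairing of $\Gamma/Z$ with $\Gamma'/Z'$ has norm at most $\mu$, and its determinant is a non-zero integer.
\end{proof}

For example, $A-A'$ defines an integral pairing of $L_A$ with $L_{A'}$, whose two kernels are the same lattice $Z$. If $A-A'$ has rank $r$, it follows that
\begin{equation}\label{two}
(\det Z)^2\leq\|A-A'\|^rd(A)d(A').
\end{equation}
For two separated points, $A-A'$ is non-singular and has norm $O(|t-t'|)$. Hence
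\begin{equation}\label{space}
|t-t'|\gg D^{-2/5}.
\end{equation}

\subsection{Basic properties}

A \emph{chain of rank $e$} is an $e$-dimensional $\Q$-vector space $U$ of linear maps $\phi:\Q^2\to\Q^{10}$ with two properties. The evaluation map $U\otimes\Q^2\to\Q^{10}$ is injective, and each space $U(\bv)=\{\phi(\bv):\phi\in U\}$ is isotropic for $\omega$. We only consider $e\in\{4,5\}$, and we identify chains that differ by an element of $\mathrm{GL}_2(\Q)$. A matrix $A$, or a point $(t,A)$, \emph{lies on $U$ with parameter} $\bv\neq\mathbf{0}$ if $U(\bv)\subseteq W_A$. The parameter is unique up to scaling, and separated points have independent parameters. For example, the rational multiples of a non-singular $B$ lie on the chain of rank $5$ formed by the maps $(q,a)\mapsto(q\x,aB\x)$.

Three matrices $A_1,A_2,A_3$ with non-singular differences lie on exactly one chain of rank $5$. For any pairwise independent $\bv_1,\bv_2,\bv_3$, it is
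$$
\{\phi:\phi(\bv_j)\in W_{A_j}\mbox{ for $j=1,2,3$}\}.
$$
Isotropy holds because the binary quadratic form $\omega(\phi(\bv),\psi(\bv))$ vanishes at each $\bv_j$. Distinct matrices on a chain of rank $5$ have non-singular difference. So two different chains of rank $5$ share at most two matrices.

A \emph{frame} is an identification of $\Q^2\otimes\R$ with $\R^2$, not necessarily rational. Given a frame and any linear map $\phi$, write
$$
\phi(1,t)=(\x_\phi(t),\z_\phi(t)),\qquad\br_\phi(t):=\z_\phi(t)-tQ\x_\phi(t).
$$
Thus $\phi(0,1)=(\x_\phi',\z_\phi')$, and $\br_\phi$ is a quadratic polynomial with leading coefficient $-Q\x_\phi'$. We call $U$ \emph{$\gamma$-accurate} on an interval $I$ if $\gamma=o(|I|)$ and
$$
\max_I|\br_\phi|\ll\gamma\max_I|\x_\phi|\qquad(\phi\in U\otimes\R).
$$
Put $|\phi|=\max_I|\x_\phi|$. For $t\in I$ we then have
\begin{equation}\label{acc}
\x'_\phi\ll\frac{\gamma|\phi|}{|I|^2},\qquad\br_\phi'(t)\ll\frac{\gamma|\phi|}{|I|},\qquad|\x_\phi(t)|\asymp|\phi|.
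\end{equation}
All of this persists when $I$ is dilated by a bounded factor.

Let $\mathcal{T}(U)$ be the set of $t\in[-H,H]$ for which there is a real $\bv\neq\mathbf{0}$ such that $|\z-tQ\x|\leq\eta|\x|$ on $(U\otimes\R)(\bv)$. It contains $t$ for every point $(t,A)$ on $U$. It is compact and semi-algebraic of bounded complexity, and so has $O(1)$ connected components. We call these the \emph{arcs} of $U$.

\begin{lemma}\label{interp}
Let $t_1,t_2,t_3\in\mathcal{T}(U)\cap I$ be distinct, and suppose that
$$
\eta|I|^2\max_i\prod_{j\neq i}|t_i-t_j|^{-1}\ll\gamma=o(|I|).
$$
Then there is a frame in which the corresponding vectors $\bv_j$ are proportional to $(1,t_j)$, and in this frame $U$ is $\gamma$-accurate on $I$. In particular, if $L\geq1$ and $U$ has an arc of length $\lambda$ with $L\eta=o(\lambda)$, then $U$ is $L^2\eta$-accurate on the $L\lambda$-neighbourhood of that arc, in a frame depending only on the arc.
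\end{lemma}

\begin{proof}
If two of the $\bv_j$ were proportional, the corresponding $t_j$ would differ by $O(\eta)$, forcing $\gamma\gg|I|$. So the frame exists. We have $|\br_\phi(t_j)|\leq\eta|\x_\phi(t_j)|$, and Lagrange interpolation gives the first assertion. For the second, use the ends and the midpoint of the arc.
\end{proof}

Whenever we choose a lattice $E\subset\Q^2$ of rank $2$, we rescale the frame so that $\det E=1$. Put $U_E:=\{\phi\in U:\phi(E)\subseteq\Z^{10}\}$. If $U$ is accurate on $I$, we view $U_E$ as a Euclidean lattice through $\phi\mapsto\x_\phi(t)$, and denote its determinant by $c(E)$. The choice of $t\in I$ affects this only by a bounded factor.

The next result says that a point near a chain of small determinant must come close to lying on it.

\begin{lemma}\label{liou}
Let $U$ have rank $e$ and be $\gamma$-accurate on $I$. Let $(t,A)$ be any point of type $(D,\gamma)$ in $I$. Suppose that $\gamma\leq y\leq|I|$ and $\beta(t,y)\leq b$, where $b\geq1$. Put $\Theta=y^{(5-e)/2}c(E)D$, and assume that
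\begin{equation}\label{small}
b^{5/2}\Theta\gamma^{e/2}=o(1).
\end{equation}
Then there is a primitive $\bv=(q,a)\in E$ with $a-qt\ll\gamma|q|$, for which the codimension $r$ of $U(\bv)\cap W_A$ in $U(\bv)$ satisfies
$$
r<e/2,\qquad|q|^{e-2r}\ll b^{(5-e)/2+r}\Theta\gamma^r.
$$
\end{lemma}

\begin{proof}
Write $M(\bv)\phi=\z-A\x$, where $(\x,\z)=\phi(\bv)$. Then $M(1,t)\phi\ll\gamma|\phi|$ and $M(0,1)\phi=Q\x_\phi(t)+\br_\phi'(t)+(tQ-A)\x_\phi'$. By \eqref{acc},
\begin{equation}\label{pencil}
M(q,a)\phi=(a-qt)\big(Q\x_\phi(t)+o(|\phi|)\big)+O(\gamma|q||\phi|).
\end{equation}
Minkowski's theorem gives a primitive $\bv=(q,a)\in E$ with $|q|\leq\gamma^{-1/2}$ and $|a-qt|\leq\gamma^{1/2}$. Pair $U_E$ with $L_A$ by
$$
(\phi,\x)\mapsto\x.M(\bv)\phi=\omega((\x,A\x),\phi(\bv))\in\Z.
$$
This pairing has rank $r$. Let $Z\subseteq U_E$ and $Z'\subseteq L_A$ be its kernels, and put $Y_0=\{(\x,A\x):\x\in Z'\}$. Note that
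$$
|(\x,A\x)|_{t,y}\ll y^{1/2}|\x|,\qquad|\phi(0,1)|_{t,y}\ll y^{-1/2}|\phi|.
$$
If $r=e$, Lemma \ref{pair} gives $\det_{t,y}Y_0\ll\Theta\gamma^{e/2}$, contrary to \eqref{mink} and \eqref{small}. Thus $Z\neq0$, and \eqref{pencil} gives $a-qt\ll\gamma|q|$. Lemma \ref{pair} now yields
\begin{equation}\label{ZZ}
\det Z\det Z'\ll(\gamma|q|)^rc(E)D.
\end{equation}

Extend $\bv$ to a basis $\bv,\bv'$ of $E$, and put $Y=Y_0+Z(\bv')$. The sum is direct, since $M(\bv')$ is injective on $Z$ by \eqref{pencil}. So $Y$ has rank $5+e-2r$. As $U(\bv)$ is isotropic, we have $Z(\bv)\subseteq Y_0$. In computing the determinant of $Y$ we may therefore replace $\bv'$ by $(0,1/q)$. This gives
$$
{\det}_{t,y}Y\ll y^{(5-r)/2}\det Z'\cdot(y^{1/2}|q|)^{r-e}\det Z\ll\Theta\gamma^r|q|^{2r-e}.
$$
If $r\geq e/2$, this is $O(\Theta\gamma^{e/2})$, which is again impossible. Hence $r<e/2$, and \eqref{mink} gives the bound for $q$.
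\end{proof}

\subsection{Choosing the lattice $E$}

To use Lemma \ref{liou} we need a lattice for which $c(E)$ is small. Let $m\in\{3,4\}$, let $\bv_j=q_j(1,s_j)\in E$ be pairwise independent, and suppose that $\|A_j-s_jQ\|\ll\gamma_0$ for $j\leq m$. Consider the integral pairing
\begin{equation}\label{big}
(\phi,(\bu_j))\mapsto\sum_{j\leq m}\bu_j.\big(\z_\phi(s_j)-A_j\x_\phi(s_j)\big)
\end{equation}
of $\Hom(E,\Z^{10})$ with $\bigoplus_jq_jL_{A_j}\subset\R^{5m}$. Its left kernel consists of those $\phi$ with $\phi(\bv_j)\in W_{A_j}$ for all $j$. We embed $\Hom(E,\Z^{10})$ in $\R^{20}$ by
$$
\phi\mapsto\big(\gamma_0\x_\phi(s_1),\br_\phi(s_1),\br_\phi(s_2),\br_\phi(s_3)\big).
$$
The image has determinant $|\det Q|(\gamma_0V)^5$, where $V=\prod_{i<j\leq3}|s_i-s_j|$. If $s_1,s_2,s_3$ lie in an interval of length $\ell$, a vector $\phi$ of norm $1$ in this embedding has $\x_\phi'\ll\ell/V$. Hence \eqref{big} has norm $O(1)$ in each of the following cases:
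\begin{enumerate}
\item $m=3$ and $\gamma_0\ell^2\ll V$;
\item $m=4$, $\gamma_0\ll\ell$ and $|s_i-s_j|\asymp\ell$ for all $i\neq j$.
\end{enumerate}

\begin{lemma}\label{three}
Let three points $(t_j,A_j)$ lie in an interval $I$ of length $\ell$, and write $\prod_{i<j}|t_i-t_j|=\xi\ell^3$. Suppose that $\eta/\xi=o(\ell)$. Then the chain of rank $5$ through them is $\eta/\xi$-accurate on $I$. Moreover there is a lattice $E$, spanned by two vectors $q_j(1,t_j)$ with $|q_j|\leq(\xi\ell)^{-1/2}$, such that
$$
c(E)\ll D^3(\xi\ell^3)^{5/2}.
$$
\end{lemma}

\begin{proof}
Use the frame of Lemma \ref{interp}. Scale the parameters $\bv_j=q_j(1,t_j)$ so that $\bv_1+\bv_2=\bv_3$, and let them span $E$. Then $|q_iq_j(t_i-t_j)|=1$ for $i\neq j$. With $V=\xi\ell^3$, this gives $q_j^2\leq\ell^2/V$ and $|q_1q_2q_3|=V^{-1/2}$. Apply Lemma \ref{pair} to \eqref{big}, with $\gamma_0=\eta$. The kernels are $U_E$ and $0$, so that $\eta^5c(E)\ll(\eta V)^5V^{-5/2}D^3$.
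\end{proof}

We can do better when the chain carries many points. Every chain that we use from now on is of the form $\{\phi:\phi(\bv_j)\in W_{A_j}\}$ for three or four of our points. Let $E_0$ be the lattice spanned by three of their parameters, scaled so that $\bv_1+\bv_2=\bv_3$. By \eqref{range}, the entries of our matrices have height $P^{O(1)}$. Relative to $E_0$, the same is then true of a basis of $U_{E_0}$, and of the primitive parameter of every point on $U$.

\begin{lemma}\label{select}
Let $U$ be $\gamma$-accurate on $I$, where $\eta\leq\gamma=o(D^{-2/5})$. Suppose that $k_0\geq T^{1/2}$ points on $U$ lie in a subinterval of $I$ of length $\ell_1$. Represent them by their primitive parameters in $E_0$. Then there are a sublattice $E\subseteq E_0$ of index $P^{O(1)}$, a set $\cV\subset E$ of $\gg P^{-\ve}k_0$ of these parameters, and numbers $X,\ell_0$ with
$$
D^{-2/5}\ll\ell_0\ll\ell_1,\qquad X^2\ell_0\gg P^{-\ve}k_0,
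$$
for which the following holds. Given a positive integer $N\leq P^{O(1)}$, we can choose $\bv_j=q_j(1,s_j)\in\cV$ for $j=1,\ldots,6$ in turn, with at least $\frac13\#\cV$ choices at each step, so that
\begin{enumerate}
\item[(i)] $q_j\asymp X$, and $|s_i-s_j|\asymp\ell_0$ for $i\neq j$;
\item[(ii)] any two of the sixteen integers $N$ and $m_{ij}:=|\det(\bv_i,\bv_j)|$, $i<j$, have greatest common divisor at most $P^\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{pencil}, the parameter of $(t,A)$ is $q(1,s)$ with $s=t+O(\gamma)$, and we may take $q>0$. By \eqref{space}, the slopes $s$ differ by $\gg D^{-2/5}$. Considering the determinants formed from three parameters, we see that $|\log q|\ll\log P$. So we may restrict $q$ to a dyadic range, at the cost of a factor $O(\log P)$.

Among all sublattices $E\subseteq E_0$ and intervals $I_0$, maximise
$$
\#\cV\cdot\big([E_0:E]/|I_0|\big)^\ve,
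$$
where $\cV$ is the set of remaining parameters that lie in $E$ and have slope in $I_0$, and we require $\#\cV\geq2$. Put $\ell_0=|I_0|$. Then $[E_0:E]\leq P^{O(1)}$ and $D^{-2/5}\ll\ell_0\ll\ell_1$, whence $\#\cV\gg P^{-O(\ve)}k_0$. After rescaling the frame we have $X\leq q\leq2X$ on $\cV$, for some $X$. The slopes then differ by at least $(2X)^{-2}$, so that $X^2\ell_0\gg\#\cV$.

By maximality, a sublattice of index $g$ in $E$ contains at most $\max\{1,g^{-\ve}\#\cV\}$ elements of $\cV$. The same bound holds for the number of slopes in an interval of length $\ell_0/g$. Suppose that $\bv_1,\ldots,\bv_{j-1}$ have been chosen, and let $N'$ be the product of $N$ and their mutual determinants. For each $i<j$ and each divisor $g>P^\ve$ of $N'$, we exclude the sublattice on which $g\mid\det(\bv_i,\bv)$. By the divisor bound, this removes $o(\#\cV)$ elements. We also exclude the slopes within a small constant multiple of $\ell_0$ of some $s_i$, which removes at most half of $\cV$. Any remaining element will serve as $\bv_j$. For (ii), note that $\gcd(m_{ij},m_{i'j})$ divides $m_{ii'}$, since $\bv_j$ is primitive.
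\end{proof}

\begin{lemma}\label{four}
In Lemma \ref{select}, suppose that $U$ has rank $4$, and that every chain of rank $5$ contains $O(k_0/T)$ of the given points. Then
$$
c(E)^2\ll P^\ve\gamma D^4\ell_1^9k_0^{-6}.
$$
\end{lemma}

\begin{proof}
Let $N$ be the index of $U_E\otimes E$ in $(U\otimes\Q^2)\cap\Z^{10}$. If $\psi\in U$ and $\psi(\bv)\in\Z^{10}$ for one primitive $\bv\in E$, then $N\psi\in U_E$. Choose $\bv_1,\ldots,\bv_4$ as in Lemma \ref{select}, in such a way that the fourth point is not on the chain of rank $5$ through the first three. Consider \eqref{big} with $m=4$ and $\gamma_0=\gamma$. Its left kernel is then exactly $U_E$, whose determinant in $\R^{20}$ is $\gg\gamma^4c(E)$.

The right kernel also has rank $4$. Put $\kappa_j=\prod_{i\neq j}(s_j-s_i)^{-1}$. For $\psi\in U\otimes\R$, the vector $(\kappa_j\x_\psi(s_j))_{j\leq4}$ pairs with $\phi$ to give
$$
\sum_{j\leq4}\kappa_j\,\omega(\psi(1,s_j),\phi(1,s_j)).
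$$
This is the third divided difference of a quadratic polynomial, so it vanishes. Hence every element of the right kernel has this form.

Put $\psi_1=q_1q_2q_3q_4\psi$. The conditions $\kappa_j\x_\psi(s_j)\in q_jL_{A_j}$ say that
$$
\psi_1(\bv_j)\in\Big(\prod_{i\neq j}m_{ij}\Big)\Z^{10}\qquad(j\leq4).
$$
The cases $j=1,2$ show that $\psi_1\in U_E$. We also have $N\psi_1\in m_{ij}U_E$ for all $i<j\leq4$. So $\psi_1$ is divisible in $U_E$ by
$$
N^{-1}\operatorname{lcm}(N,m_{12},\ldots,m_{34})\gg P^{-\ve}\prod_{i<j\leq4}m_{ij}\gg P^{-\ve}(X^2\ell_0)^6,
$$
by (i) and (ii). Since $|\kappa_j|\asymp\ell_0^{-3}$, the right kernel has determinant $\gg P^{-\ve}(X^8\ell_0^3)^4c(E)$. Lemma \ref{pair} now gives
$$
\gamma^4X^{32}\ell_0^{12}c(E)^2\ll P^\ve\gamma^5\ell_0^{15}X^{20}D^4.
$$
The result follows, since $X^{-2}\ll P^\ve\ell_0/k_0$ and $\ell_0\ll\ell_1$.
\end{proof}

For chains of rank $5$ we need to control Pl\"ucker vectors, rather than $U_E$.

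\begin{lemma}\label{five}
Under the hypotheses of Lemma \ref{select}, suppose that $U$ has rank $5$ and $k_0\gg T$. Then we may choose $E$ and $X$ in that lemma, and a basis $\phi_1,\ldots,\phi_5$ of $U$, so that the quintic form
$$
\Psi(\bv):=\phi_1(\bv)\wedge\cdots\wedge\phi_5(\bv)
$$
has integer coefficients with respect to a basis of $E$, and
$$
\det(\x_{\phi_1}(t),\ldots,\x_{\phi_5}(t))\ll P^\ve DX^{-5}\qquad(t\in I).
$$
\end{lemma}

\begin{proof}
Let $\Phi$ be the quintic formed from a basis of $U_{E_0}$, and put $N=[\Z^{10}:U_{E_0}\otimes E_0]$. If $\bv,\bv'$ is a basis of $E_0$, then $\Phi(\bv)\wedge\Phi(\bv')=\pm N$, so the content of $\Phi(\bv)$ divides $N$. We retain $\gg P^{-\ve}k_0$ points for which this content has the same value $g$, and apply Lemma \ref{select} to them. Put $m=\prod_{i<j}m_{ij}$. The identity
$$
\Phi(\bv)=\sum_{j\leq6}\Phi(\bv_j)\prod_{i\neq j}\frac{\det(\bv,\bv_i)}{\det(\bv_j,\bv_i)}
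$$
shows that $m\Phi/g$ has integer coefficients on $E$. So does $\Phi$, and hence so does $\Psi=\gcd(m,g)\Phi/g$. By (ii), $\Psi(\bv_1)$ is $O(P^\ve)$ times a primitive vector. Its coordinate formed from the five $\x$-rows is therefore $O(P^\ve D)$. That coordinate is $q_1^5$ times the stated determinant at $t=s_1$, and \eqref{acc} completes the proof.
\end{proof}

\subsection{Matrices proportional on a hyperplane}

One special configuration will have to be counted directly.

\begin{lemma}\label{couple}
Suppose that, on some rational hyperplane, the matrices of a set of points all restrict to multiples of one linear map. Then, with $O(1+P^\ve HD^{1/2}\eta^{1/4})$ exceptions, these points lie on $O(P^\ve)$ chains of rank $5$.
\end{lemma}

\begin{proof}
Let $\bh\in\Z^5$ be a primitive normal to the hyperplane. After discarding $O(1)$ points near $t=0$, we have $|A\x|\asymp|t||\x|$ for all $\x$. Clearing denominators in one of the matrices, we obtain an integer matrix $B$ of norm $P^{O(1)}$. Every matrix then has the shape
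$$
A=s(B+\rho\bh\bh^T),\qquad s,\rho\in\Q,\qquad|s|\,\|B\|\asymp|t|.
$$
Here $s$ is an eigenvalue of $B^{-1}A$, and so has height $P^{O(1)}$. It determines the point, since differences of our matrices are non-singular.

Write $s=s_0a/q$, where $s_0\in\Q$ is composed of primes dividing $\det B$, and $a,q$ are positive integers coprime to each other and to $\det B$. We divide the points into $O(P^\ve)$ classes, in each of which $s_0$ is fixed, $a\asymp a_0$ and $q\asymp q_0$. If $\rho$ is constant on a class, the class lies on a chain of rank $5$. We shall show that any other class has cardinality $K\ll P^\ve HD^{1/2}\eta^{1/4}$.

Write the matrix of $i\times i$ minors of $B+\rho\bh\bh^T$ as $C_i+\rho C_i'$, and define
$$
\Gamma(s):=\{(m,m')\in\Q^2:\mbox{$s^i(mC_i+m'C_i')$ is integral for $0\leq i\leq5$}\}.
$$
Then $d(A)(1,\rho)\in\Gamma(s)$. To find the determinant of this lattice, let $Y$ consist of the integer vectors $(\x,sB\x)$ with $\bh.\x=0$. Let $\iota(s)$ be the index of its $\x$-projection in $\{\x\in\Z^5:\bh.\x=0\}$. The symplectic complement of $Y$ consists of vectors $\bw=(\x,sB\x+\nu\bh)$. Up to sign, the exterior product of $\bw$ with a basis of $Y$ has as coordinates the entries of the matrices $s^i(mC_i+m'C_i')$, where $(m,m')=\iota(s)(\bh.\x,\nu/s)$. This identifies $\Gamma(s)$ with $Y^\perp/Y$. Since $\omega$ is unimodular on $Y^\perp/Y$, the latter has determinant $1$ in the coordinates $(\bh.\x,\nu)$. Thus
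$$
\det\Gamma(s)=\iota(s)^2/|s|.
$$

We claim that $\boldsymbol{\xi}:=aq^{-4}d(A)(1,\rho)$ lies in $\Gamma(s_0)$. This is clear locally at primes dividing $\det B$. Let $p$ be any other prime. Then $C_i$ and $C_i'$ are independent modulo $p$ for $i=1$ and $i=4$. Indeed, for $i=4$ they have, up to signs and ordering of entries, the same span as $B^{-1}$ and $B^{-1}\bh\bh^TB^{-1}$. So $s^id(A)(1,\rho)\in\Z_p^2$ for $i=1,4$. Using $i=4$ if $p\mid q$, and $i=1$ otherwise, we obtain the claim. We also see that $q^4\mid d(A)$.

Each value $\boldsymbol{\xi}=(m,m')$ arises from $O(P^\ve)$ points of the class. Indeed, it determines $\rho$, and $a\mid m$. Moreover $q$ divides the numerator of $ms_0^5\det(B+\rho\bh\bh^T)$, because $a^4/q$ times this number is the non-zero integer $d(A)\det A$.

Put $\sigma=|s_0|a_0/q_0$. For two points of the class we have
$$
(\rho-\rho')\bh\bh^T=(t/s-t'/s')Q+O(\eta/\sigma).
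$$
Restricting to the hyperplane gives $t/s-t'/s'\ll\eta/\sigma$, whence $\rho-\rho'\ll\eta/(\sigma|\bh|^2)$. So the vectors $\boldsymbol{\xi}$ lie in a parallelogram centred at the origin, of area $O(a_0^2q_0^{-8}D^2\eta/(\sigma|\bh|^2))$. They are not all proportional, so their number is at most a constant times this area divided by $\det\Gamma(s_0)$. With $z=|\bh|\iota(s_0)$, we obtain
$$
K\ll P^\ve a_0q_0^{-7}D^2\eta z^{-2}.
$$
We also have $K\ll a_0q_0$. Combining these bounds with weights $1/4$ and $3/4$ gives
$$
K\ll P^\ve\frac{a_0D^{1/2}\eta^{1/4}}{q_0z^{1/2}}\ll P^\ve\frac{HD^{1/2}\eta^{1/4}}{\|s_0B\|z^{1/2}}.
$$
Finally, $z$ is the determinant of a sublattice of $\Z^5$ of rank $4$, which $s_0B$ maps injectively into $\Z^5$. Hence $z\geq1$ and $\|s_0B\|^4z\geq1$, and the last denominator is at least $1$.
\end{proof}

\section{Rational matrices near a line}\label{count}

We now prove Proposition \ref{p2}. Put
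$$
\Delta:=D^{-1/2}\eta^{-1/4},
$$
which is the average spacing that we wish to establish. Assume $\DC(H)$, \eqref{range} and $\Delta\leq H$. Our main task is to show that
\begin{equation}\label{rec}
N(D,\eta,H)\ll P^\ve\big(T^3H/\Delta+T^{-3}N(D',\eta',H')\big),
\end{equation}
where $D'=P^\ve D$, $\eta'\asymp T^8\eta$ and $H\leq H'\ll H$.

\subsection{Division into cells}

Take a separated set of maximal size. By \eqref{beta}, it contains $O(P^\ve TH/\Delta)$ points with $\eta\beta(t,\eta)\geq\Delta/T$, and we discard these. To each remaining point we attach the least $b\in\{1,2,4,\ldots\}$ such that
\begin{equation}\label{b}
\beta(t,y)\leq b,\qquad\mbox{where }\ell:=\frac{\Delta}{Tb},\quad y:=\min\{\ell,1\}.
\end{equation}
If $\Delta\geq T$ then $b=1$. In general, the monotonicity of $y\beta(t,y)$ shows that \eqref{b} holds once $\ell\leq\eta$. So only $O(\log P)$ values of $b$ occur, and we fix one of them.

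Divide $\R$ into intervals of length $\ell$, which we call cells. Our points occupy
$$
O\big(P^\ve H/(b\ell)\big)=O(P^\ve TH/\Delta)
$$
cells. This is trivial if $b=1$. Otherwise it follows from \eqref{beta}, since $\beta(t,2\ell)>b/2$ at each point. The cells with at most $2T^2$ points therefore make an acceptable contribution to \eqref{rec}. After a further dyadic division, it suffices to treat a set $\cS$ of points satisfying \eqref{b}, such that each occupied cell contains between $k$ and $2k$ of them, where $k\geq T^2$. By \eqref{space} we have $T^2\ll\ell D^{2/5}\leq\Delta D^{2/5}/T$. Thus
\begin{equation}\label{basic}
D^{-2/5}\ll y,\qquad\eta\ll T^{-12}D^{-2/5},\qquad D^2\ell^4\eta=(Tb)^{-4}.
\end{equation}

\begin{lemma}\label{close}
The points of $\cS$ in any one cell lie on a chain of rank $4$ or $5$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{three} to any three of the points. By \eqref{space},
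$$
\gamma:=\eta/\xi\ll\eta\ell^3D^{6/5}\leq T^{-3}D^{-2/5},
$$
so that $\gamma=o(y)$. By \eqref{basic}, the quantity $\Theta=c(E)D$ satisfies
$$
\Theta\gamma^2\ll(\xi/\ell)^{1/2}(Tb)^{-8},\qquad\Theta\gamma^{5/2}\ll(Tb)^{-8}.
$$
Hence Lemma \ref{liou} applies to any fourth point $(t,A)$ in the cell. If $r=2$, it gives $q\ll T^{-8}(\xi/\ell)^{1/2}$. The determinant of $\bv$ with each of the two vectors $q_j(1,t_j)$ spanning $E$ is then $O(|qq_j|\ell)=O(T^{-8})$, which is impossible. So $r\leq1$. In other words, $W_A$ meets some space of the chain through any three of the points in dimension at least $4$.

Now fix three points, and let $U_5$ be the chain through them, with parameters $\bv_1$, $\bv_2$ and $\bv_1+\bv_2$. For $j\geq3$ we may write
$$
W_{A_j}=\{\phi(\bv_1)+(R_j\phi)(\bv_2):\phi\in U_5\}.
$$
Here $R_3=1$, and each $R_j$ is invertible and self-adjoint for the non-degenerate symmetric form $\omega(\phi(\bv_1),\psi(\bv_2))$. The spaces of the chain through $A_1,A_2,A_i$ are $W_{A_2}$ and the graphs of the multiples of $R_i$. So for all $i,j\geq3$ there is a rational $\mu\neq0$ for which $R_j-\mu R_i$ has rank at most $1$.

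Taking $i=3$, we get $R_j=\lambda_j+N_j$, with $\lambda_j\in\Q$ and $N_j$ of rank at most $1$. For general $i$ it follows that $\lambda_j=\mu\lambda_i$, and that $N_j-\mu N_i$ has rank at most $1$. By self-adjointness, the non-zero $N_j$ are therefore proportional. The common kernel of the $N_j$ in $U_5$ is the required chain.
\end{proof}

Let $\cS_5$ consist of the points in those cells for which some chain of rank $5$ contains at least $k/T$ points of the cell. Put $\cS_4=\cS\setminus\cS_5$.

\subsection{Estimating $\#\cS_5$}

To each cell of $\cS_5$ we attach such a chain $U$, together with an arc $I$ of $U$ containing $\gg k/T$ of the points in question. Then $|I|\gg TD^{-2/5}$ by \eqref{space}. By Lemma \ref{interp} there is a frame in which $U$ is $\eta$-accurate on $I$, and $T^8\eta$-accurate on the $T^4|I|$-neighbourhood of $I$. Apply Lemma \ref{five} with $\gamma=\eta$ and $\ell_1=\min\{\ell,|I|\}$. Let $G(\bv)$ be the coordinate of $\Psi(\bv)$ formed from the five $\x$-rows. For $s$ within $O(T^4|I|)$ of $I$ we have $|G(1,s)|\asymp c$, say, where
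\begin{equation}\label{cX}
c\ll P^\ve DX^{-5},\qquad X^2\gg\frac{k}{P^\ve T\ell_1}\geq\frac{T}{P^\ve\ell}.
\end{equation}
The next lemma is the only place in this section where $\DC(H)$ is used.

\begin{lemma}\label{short}
We have $T^4|I|<H$.
\end{lemma}

\begin{proof}
Suppose not. Then $U$ is $T^8\eta$-accurate on $[-H,H]$. Put $\mu=T^8\eta/H^2$. By \eqref{acc}, we have $\x_\phi'\ll\mu|\phi|$, while $\x_\phi(0)$, $\z_\phi(0)$ and $\z_\phi'$ are $O(|\phi|)$. So a coordinate of $\Psi(q,a)$ involving $j$ of the $\x$-rows is
\begin{equation}\label{pl}
\ll c\,(|q|+\mu|a|)^j(|q|+|a|)^{5-j}.
\end{equation}
Moreover $G(q,a)=c_1\prod_{i\leq5}(q-\vartheta_ia)$, with $|c_1|\asymp c$ and $\vartheta_i\ll\mu$. By \eqref{basic}, \eqref{cX} and the inequality $\ell\leq H/T$, we have
$$
\mu=o(1),\qquad c^2\mu\ll P^\ve T^3D^2\ell^5\eta H^{-2}\leq P^\ve T^{-2}.
$$

Choose a primitive $\bv_0=(q_0,a_0)\in E$ with $|q_0|\leq\mu^{1/2}$ and $|a_0|\leq\mu^{-1/2}$. By \eqref{pl}, the coordinates of $\Psi(\bv_0)$ with $j\geq3$ are $O(c\mu^{1/2})$, and so they vanish. The $\x$-projection of $U(\bv_0)$ therefore has dimension at most $2$. Hence $\bv_0$ is a zero of $G$ of some multiplicity $m\geq3$, and $q_0\ll\mu|a_0|$. By Gauss's lemma, the form $G(\bv)/\det(\bv,\bv_0)^m$ takes a non-zero integer value at $\bv_0$. Thus
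$$
1\ll c|a_0|^{-m}(\mu|a_0|)^{5-m},
$$
which implies that $|a_0|^5\ll1+c$. Now \eqref{pl} shows that all the coordinates of $\Psi(\bv_0)$ with $j\geq1$ vanish. Hence $\x=\mathbf{0}$ on $U(\bv_0)$, and $G(\bv)=c_1(\det(\bv,\bv_0)/a_0)^5$.

Extend $\bv_0$ to a basis $\bv_0,\bv'$ of $E$. Then $U(\bv'+u\bv_0)$ is the graph of $A+uB$, for certain rational symmetric matrices $A$ and $B$. Taking leading coefficients in $u$ in the coordinates of $\Psi(\bv'+u\bv_0)$, we see that
$$
d(B)\leq|G(\bv')|\ll c|a_0|^{-5}.
$$
Modulo $\R\bv_0$ we have $\bv'\equiv\pm(1/a_0,0)$. So $B$ maps $\pm\x_\phi(0)/a_0$ to the $\z$-part of $\phi(\bv_0)$, and $\|B\|\ll a_0^2$. The determinant of $\bv_0$ with a vector of $\cV$ is a non-zero integer of size $O(|a_0|X)$, so that $|a_0|\gg1/X$. Altogether,
$$
\|B\|^4d(B)^2\ll c^2X^2\ll P^\ve D^2\ell^4T^{-4}\leq P^\ve T^{-8}\eta^{-1}.
$$
Comparing the two ends of $I$, we find a real $\lambda$ with $\|Q-\lambda B\|\leq2\eta/|I|$. This is $o(1)$, and is at most $2T^4\eta/H$. Since $\eta\geq P^{-2}$, the left hand side of \eqref{DC} is $O(P^\ve T^{-4})$, which is a contradiction.
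\end{proof}

We now prolong the chain. With $s_1$ the slope of a vector of $\cV$, consider the norm
$$
\max\big\{|q|/X,\ |a-qs_1|/(XT^4|I|)\big\}
$$
on $\R^2$. Two independent vectors of $E$ have norm $O(1)$. Hence $E$ has a basis $\mathbf{e}_1,\mathbf{e}_2$ with norms $\mu_1,\mu_2\ll1$, where $\mu_1\mu_2\asymp(X^2T^4|I|)^{-1}$. Choose signs so that their $q$-coordinates are non-negative. As $\det E=1$, the $q$-coordinate of some $\mathbf{e}_i$ is $\gg X\mu_i$. Taking combinations with coprime positive coefficients of orders $1/\mu_1$ and $1/\mu_2$, we obtain $\gg X^2T^4|I|$ primitive vectors $\bv=q(1,s)$, with $q\asymp X$ and with $s$ within $O(T^4|I|)$ of $I$.

For each of these, $U(\bv)=W_A$ with $\|A-sQ\|\ll T^8\eta$ and $d(A)\leq|G(\bv)|\ll P^\ve D$. Thus $(s,A)$ is a point of type $(D',\eta')$, and it lies in $[-H',H']$ by Lemma \ref{short}. Call these the new points. Writing $\lambda=\max\{\ell,|I|\}$, we see from \eqref{cX} that the arc has produced
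\begin{equation}\label{new}
\gg P^{-\ve}T^3k\lambda/\ell\geq P^{-\ve}T^5
\end{equation}
new points, with distinct matrices.

It remains to control coincidences between different arcs. Restrict $\lambda$ to a dyadic range, and let $K$ be the number of points of $\cS_5$ in the corresponding cells. Divide $\R$ into windows of length $\asymp T^4\lambda$, and assign each pair $(U,I)$ to the window containing the midpoint of $I$. If a window receives $h$ pairs, then the cells attached to them contain $O(\min\{h,T^4\}k\lambda/\ell)$ points. Each chain has $O(1)$ arcs, so we can retain $\asymp\min\{h,T^4\}$ of these pairs, belonging to distinct chains. Two chains share at most two matrices. By \eqref{new}, we lose a negligible proportion of the new points on deleting the shared ones. Summing over the windows, we obtain $\gg P^{-\ve}T^3K$ new points, and those from any one window have distinct matrices.

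Divide $[-H',H']$ into intervals of length at most $\eta'$ and at least $\eta'/2$. Each receives new points from $O(1)$ windows. By \eqref{basic} we have $D'^2\eta'^5=o(1)$. So \eqref{two} shows that each interval receives at most one point from each pair $(U,I)$, and hence $O(T^4)$ in all. The intervals in which only one matrix occurs account for $O(N(D',\eta',H'))$ new points.

Suppose that two different matrices $A,A'$ occur in an interval. In \eqref{two} we then have $1\leq r\leq4$, and so $L_A$ contains a non-zero $\x$ with
$$
\eta'|\x|^2\ll(D'^2\eta'^5)^{1/(5-r)}\leq D'^{1/2}\eta'^{5/4}.
$$
Hence $\beta(t,\eta')\gg D'^{-1/2}\eta'^{-5/4}$ throughout the interval. By \eqref{beta}, the number of such intervals is $O(P^\ve HD'^{1/2}\eta'^{1/4})=O(P^\ve T^2H/\Delta)$. Therefore
$$
P^{-\ve}T^3K\ll N(D',\eta',H')+P^\ve T^6H/\Delta.
$$
Summing over the dyadic ranges, we find that $\#\cS_5$ is acceptable for \eqref{rec}.

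\subsection{Estimating $\#\cS_4$}

Let $J$ be a cell of $\cS_4$, with centre $t_J$. By Lemma \ref{close} its points lie on a chain $U$ of rank $4$. Some arc $I_1$ of $U$ contains $\gg k$ of them. Put
$$
\ell_1:=\min\{\ell,|I_1|\},\qquad L:=\frac{kb\ell}{\ell_1}=\frac{k\Delta}{T\ell_1},\qquad\gamma:=L^2\eta.
$$
By \eqref{space} we have $\ell_1\gg kD^{-2/5}$, and so $\gamma\ll T^{-2}\Delta^2D^{4/5}\eta\leq T^{-2}D^{-2/5}$.

Consider the arcs $I$ of $U$ whose distance from $t_J$ is at most $L|I|$. These include $I_1$. Let $\lambda$ be the greatest of their lengths, and put
$$
J^*:=[t_J-L\lambda,\,t_J+L\lambda]\supseteq J.
$$
No arc meeting $J^*$ is longer than $\lambda$. By Lemma \ref{interp}, $U$ is $\gamma$-accurate on $J^*$ in a suitable frame. Lemma \ref{four}, applied to the points in $J\cap I_1$, gives a lattice $E$ with
$$
(c(E)D\gamma)^2\ll P^\ve\gamma^3D^6\ell_1^9k^{-6}\leq P^\ve b^6D^6\ell^9\eta^3.
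$$
By \eqref{basic}, this says that
\begin{equation}\label{c4}
c(E)D\gamma\ll P^\ve T^{-6}b^{-3}\ell^{-3/2}.
\end{equation}

Since $\gamma\leq y\leq\ell$, condition \eqref{small} holds with $e=4$. So Lemma \ref{liou} applies to every point of $\cS$ in $J^*$. If the point is not on $U$, then $r=1$, and $t$ is within $O(\gamma)$ of the slope of a primitive $(q,a)\in E$ with
$$
q^2\ll b^{3/2}\ell^{1/2}c(E)D\gamma\ll1/\Delta.
$$
Such slopes differ by $\gg\Delta$, and by \eqref{space} each accounts for $O(1)$ points. Thus
\begin{equation}\label{off}
\#\{\mbox{points of $\cS$ in $J^*$ that are not on $U$}\}\ll1+|J^*|/\Delta.
\end{equation}
The points in $J^*$ that are on $U$ lie in $O(1)$ arcs of length at most $\lambda$. Their number is
$$
\ll k(1+\lambda/\ell)\ll k\lambda/\ell_1=TL\lambda/\Delta.
$$
Altogether, $J^*$ contains $O(T|J^*|/\Delta)$ points of $\cS$.

Suppose first that $|J^*|\leq6H$ for every cell $J$ of $\cS_4$. The intervals $J^*$ cover $\cS_4$ and lie in $[-5H,5H]$. Passing to a subcover of multiplicity at most $2$, we obtain $\#\cS_4\ll TH/\Delta$.

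Otherwise some $J^*$ contains $[-H,H]$. We fix it, together with its chain $U$. By \eqref{off}, all but $O(H/\Delta)$ points of $\cS$ lie on $U$. Since $D\ell^{3/2}\gg1$, \eqref{c4} gives $c(E)\gamma=o(1)$. We may therefore apply Lemma \ref{liou} to $(t,A)=(0,0)$, with $D$, $y$ and $b$ replaced by $1$. Suppose that $r=1$. Then $q^2\ll c(E)\gamma$, and \eqref{ZZ} gives
$$
\det Z\det Z'\ll(c(E)\gamma)^{3/2}=o(1).
$$
However, $\det Z'\geq1$. Also $\det Z\gg1$, since $Z\otimes E$ is a sublattice of $\Z^{10}$ with determinant $O((\det Z)^2)$. Hence $r=0$, and there is a rational $\bv_0\neq\mathbf{0}$ such that $\z=\mathbf{0}$ on $U(\bv_0)$.

Now interchange $\x$ with $\z$ and $q$ with $a$, and replace $Q$ by $Q^{-1}$. This replaces $\br_\phi(t)$ by $-t^2Q^{-1}\br_\phi(1/t)$. It therefore preserves $\gamma$-accuracy on $[-1,1]$, and changes $c(E)$ by a bounded factor. The same argument gives a rational $\bv_\infty\neq\mathbf{0}$ such that $\x=\mathbf{0}$ on $U(\bv_\infty)$.

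Thus $\phi(\bv_0)=(\x,\mathbf{0})$ and $\phi(\bv_\infty)=(\mathbf{0},B_0\x)$, where $\x$ runs over a rational hyperplane as $\phi$ runs over $U$, and $B_0$ is a linear map on this hyperplane. A matrix on $U$ has a parameter $\bv_0+s\bv_\infty$, and so restricts to $sB_0$. Hence Lemma \ref{couple} applies to the points on $U$. By the definition of $\cS_4$, any chain of rank $5$ contains at most $\#\cS_4/T$ of its points. It follows that
$$
\#\cS_4\ll P^\ve H/\Delta+P^\ve T^{-1}\#\cS_4,
$$
and so $\#\cS_4\ll P^\ve H/\Delta$. This completes the proof of \eqref{rec}.

\subsection{Derivation of Proposition \ref{p2}}

If $\Delta>H$, we increase $D$ until $\Delta=H$. So we may assume that $\Delta\leq H$, and we must show that $\nu:=N(D,\eta,H)\Delta/H$ is $O(T^4)$. If $\eta\geq D^{-2/5}$, then $\Delta\leq D^{-2/5}$. In this case \eqref{space}, whose proof did not use \eqref{range}, gives $\nu\ll1$. Otherwise \eqref{rec} applies and gives
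$$
\nu\ll P^\ve(T^3+T^{-1}\nu'),
$$
where $\nu'$ is formed from $(D',\eta',H')$. The hypotheses $\DC(H)$ and $\Delta\leq H$ are inherited by the new parameters. Each step multiplies $\eta$ by a factor of order $T^8$, so we reach the first case after $O(1/\delta)$ steps, during which $H$ remains $O(P)$. Hence $\nu\ll P^\ve T^3$, and Proposition \ref{p2} follows.

\end{document}
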